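\documentclass[11pt,reqno]{amsart}

\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\dist}{\mathrm{dist}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\spec}{\mathrm{sp}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cb}{\mathrm{cb}}

\title{Perturbations of non-separable UHF and approximately finite dimensional $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A $C^*$-algebra sufficiently close to a UHF algebra of any cardinality is shown to be isomorphic to it. In contrast, a simple non-separable AF-algebra can have arbitrarily small perturbations into which it does not embed, or which are not AF.
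\end{abstract}

\maketitle

\section{Introduction}

The Kadison-Kastler distance between two operator algebras on the same Hilbert space is the Hausdorff distance between their unit balls. It was introduced in \cite{KK}, together with the problem of deciding whether sufficiently close algebras are isomorphic. The answer is positive for separable approximately finite dimensional (AF) algebras, by work of Phillips and Raeburn \cite{PR} and of Christensen \cite{Chr}, and more generally for separable nuclear $C^*$-algebras, by a theorem of Christensen, Sinclair, Smith, White and Winter \cite{CSSWW}. Recent preprints give a positive answer for all von Neumann algebras \cite{OA1}, and examples of close separable $C^*$-algebras which are not unitarily conjugate \cite{OA2}.

Hirshberg, Kirchberg and White obtained a one-sided version of the nuclear theorem: a separable nuclear $C^*$-algebra embeds into any $C^*$-algebra that nearly contains it \cite[Section 2]{HKW}. Their main tool is a system of completely positive approximations made of convex combinations of order zero maps. Castillejos proved that the number of summands in these combinations can stay bounded only if finite subsets of the algebra can be approximated by finite dimensional subalgebras \cite{Cas}. Neither of these two approximation theorems needs separability. The perturbation theorems do use it, since they assemble a $^*$-homomorphism from a sequence of maps defined on finite sets. Beyond the separable case, even the local approximation property in \cite{Cas} is strictly weaker than being an inductive limit of finite dimensional algebras, as Farah and Katsura showed \cite{FK}.

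Some restriction is certainly needed. Choi and Christensen used extensions to construct arbitrarily close non-separable $C^*$-algebras which are not isomorphic \cite{CC}, and Farah recast their construction in terms of gaps in the Calkin algebra \cite[Chapter 14]{Far}. These examples depend on an ideal. They do not decide what happens to simple AF-algebras, or to the most basic of these, the tensor products of uncountably many matrix algebras.

In this note we settle both cases, with opposite answers. Every $C^*$-algebra sufficiently close to a UHF algebra is isomorphic to it, whatever the number of tensor factors (Theorem \ref{uhf}). On the other hand, there is a simple unital AF-algebra on a separable Hilbert space, every neighbourhood of which contains $2^{\aleph_1}$ simple AF-algebras that do not embed into one another (Theorem \ref{af}). The same examples show that the near inclusion theorem fails for a non-separable commutative algebra and a simple AF target. Finally, being an inductive limit of finite dimensional algebras is itself not preserved by small perturbations, even of simple algebras (Theorem \ref{not af}). No axioms beyond ZFC are used.

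The positive result rests on the fact that perturbations of independent tensor factors add up, which forces all but countably many of them to vanish. This is in the spirit of Sakai's theorem on derivations of UHF algebras \cite{Sak}. Theorem \ref{af} starts from a small angle version of the algebra of Akemann and Doner \cite{AD}, built from a Luzin family as in \cite{BK} (see also \cite{CFO}), and makes it simple by the inductive limit construction of Goodearl \cite{Goo}. We claim no novelty for the non-simple building block. The point is to find obstructions which survive in the simple limit.

\section{Preliminaries}

Here we fix notation and prove the lemmas needed in the next section. Tensor products of $C^*$-algebras are minimal, and a unital subalgebra contains the unit of the ambient algebra. The \emph{density} of a $C^*$-algebra is the least cardinality of a dense subset. A $^*$-algebra is \emph{locally finite} if each of its finite subsets generates a finite dimensional $^*$-algebra.

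\begin{definition}
A $C^*$-algebra is \emph{UHF} if it is a tensor product $\bigotimes_{i\in I}M_{k_i}$ of full matrix algebras over some set $I$. It is \emph{AF} if it has a directed family of finite dimensional $C^*$-subalgebras with dense union, or equivalently a dense locally finite $^*$-subalgebra. It is \emph{locally AF} if every finite subset can be approximated arbitrarily well from a finite dimensional $C^*$-subalgebra.
\end{definition}

The locally AF algebras are those of nuclear dimension zero \cite{WZ}, and are the ones called AF in \cite{Cas}.

We write $d(A,B)$ for the Kadison-Kastler distance and put $d_{\cb}(A,B)=\sup_n d(M_n(A),M_n(B))$. Our near inclusions will always be complete: $A\subset_\gamma B$ means that
\[
\dist\big(x,M_n(B)\big)\leq\gamma\|x\|\qquad\text{for all }n\in\mathbb N\text{ and }x\in M_n(A).
\]
We call $A$ and $B$ \emph{$\gamma$-close} if $A\subset_\gamma B$ and $B\subset_\gamma A$. This holds if $d_{\cb}(A,B)\leq\gamma$, and it implies $d_{\cb}(A,B)\leq2\gamma$.

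The first two parts of the following theorem are due to Christensen (\cite[Sections 3, 4 and 6]{Chr}, see also \cite[Section 2]{CSSWW}). The third is \cite[Theorem 4.3]{CSSWW}, though we only need the AF case from \cite{Chr,PR}.

\begin{theorem}\label{known}
For every $\varepsilon>0$ there is $\delta>0$ with the following property. If $A,B\subset B(H)$ are $C^*$-algebras, $A$ is nuclear and $d(A,B)<\delta$, then
\begin{enumerate}[(i)]
\item $d_{\cb}(A,B)<\varepsilon$;
\item some unitary $u\in B(H)$ with $\|u-1\|<\varepsilon$ conjugates the weak closure of $B$ onto that of $A$;
\item $A\cong B$, provided that $A$ is separable.
\end{enumerate}
\end{theorem}

The next lemma collects two standard estimates.

\begin{lemma}\label{near}
Let $P,Q,X,Y$ be unital subalgebras of a unital $C^*$-algebra.
\begin{enumerate}[(i)]
\item If $P$ is UHF and commutes with $Q$, $P\subset Y$ and $Q\subset_\sigma Y$, then $C^*(P,Q)\subset_\sigma Y$.
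\item If $X\subset_\sigma Y$ with $0\leq\sigma\leq1/10$, and $Y\subset_{1/5}X$, then $Y\subset_{4\sigma}X$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i) we may assume that $P=M_k$, with matrix units $e_{pq}$. Every $x\in M_n(C^*(P,Q))$ has the form $\sum_{p,q}e_{p1}x_{pq}e_{1q}$, where the matrix $(x_{pq})\in M_k(M_n(Q))$ has norm $\|x\|$. The row $(e_{p1})_p$ and the column $(e_{1q})_q$ have norm one, so it suffices to approximate $(x_{pq})$ by a matrix over $Y$.

For (ii), let $r$ be the least constant with $Y\subset_rX$. Given a contraction $y\in M_n(Y)$, choose $x\in M_n(X)$ and $y'\in M_n(Y)$ with $\|y-x\|\leq1/4$ and $\|x-y'\|\leq2\sigma$. Then $\|y-y'\|\leq1/2$, so $\dist(y,M_n(X))\leq2\sigma+r/2$. Hence $r\leq4\sigma$.
\end{proof}

Let $A=\bigotimes_{i\in I}M_{k_i}$, and let $N$ be its \emph{tracial closure}, that is, its weak closure in the GNS representation of its trace. For $J\subset I$, let $A_J\subset A$ be the tensor product of the factors indexed by $J$, let $N_J\subset N$ be its weak closure, and let $E_J:N\longrightarrow N_J$ be the trace preserving conditional expectation. Then $E_J(A)=A_J$ and $E_JE_{J'}=E_{J\cap J'}$. By approximation in the trace norm, every element of $N$ lies in $N_J$ for some countable $J$. If $J$ is finite, $E_{I\setminus J}(y)$ is the average of $uyu^*$ over the unitary group of $A_J$. For general $J$ it is a weak limit of such averages, so
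\begin{equation}\label{average}
\|y-E_{I\setminus J}(y)\|\leq\sup\{\|uyu^*-y\|:u\in A_J\text{ unitary}\}.
\end{equation}
The same holds for $y\in M_n(N)$, with the expectations acting entrywise and $u$ acting as $1\otimes u$. For such $y$ we put
\[
[y]=\dist\big(y,M_n(A)\big).
\]
This seminorm is unchanged when $y$ is multiplied by a unitary in $M_n(A)$ or tensored with an identity matrix.

The following lemma is the main ingredient in the proof of Theorem \ref{uhf}. It gives conditions under which distances to $A$ add up. It matters that each $y_i$ has its own matrix factor.

\begin{lemma}\label{add}
Let $J_1\subset\cdots\subset J_{m+1}\subset I$ and $\varepsilon,\rho>0$. For $1\leq i\leq m$, let $y_i\in M_{n_i}\otimes N_{J_{i+1}}$ be self-adjoint, and regard it as an element of $M_{n_1}\otimes\cdots\otimes M_{n_m}\otimes N$. Suppose that
\begin{enumerate}[(a)]
\item $[uy_iu^*-y_i]\leq\varepsilon$ for every $i$ and every unitary $u\in A_{J_i}$;
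\item $[Y_\sigma]<\rho$ for every $\sigma\in\{-1,1\}^m$, where $Y_\sigma=\sum_i\sigma_iy_i$.
\end{enumerate}
Then $\sum_i[y_i]\leq14\rho+42m\varepsilon$.
\end{lemma}

\begin{proof}
We first estimate the numbers
\[
o_i=\inf_{F\text{ finite}}\ \sup\{\|uy_iu^*-y_i\|:u\in A_{J_i\setminus F}\text{ unitary}\}.
\]
By (b) there is a finite set $F_0$ such that every $Y_\sigma$ is within $\rho$ of a matrix over $A_{F_0}$. Thus
\begin{equation}\label{deep}
\|uY_\sigma u^*-Y_\sigma\|\leq2\rho\qquad\text{for every unitary }u\in A_{I\setminus F_0}.
\end{equation}
For $1\leq i\leq m$ we will choose pairwise disjoint finite sets $F_i\subset J_{i+1}$, unitaries $u_i\in A_{F_i\setminus F_0}$ and self-adjoint elements $t_i\in M_{n_i}\otimes A_{F_i}$, such that $s_i=u_iy_iu_i^*-y_i$ satisfies
\begin{equation}\label{choice}
\|s_i-t_i\|\leq6\varepsilon\qquad\text{and}\qquad\max\spec(s_i)\geq o_i-\varepsilon.
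\end{equation}

Suppose this has been done below $i$, and put $D=F_1\cup\cdots\cup F_{i-1}\subset J_i$. Averaging (a) shows that $E_{I\setminus D}(y_i)-y_i$ is within $2\varepsilon$ of a matrix over $A_{F'}$, for some finite set $F'$. Choose a unitary $u_i$, supported on a finite subset of $J_i\setminus(F_0\cup F'\cup D)$, with $\|s_i\|\geq o_i-\varepsilon$. Replacing $u_i$ by $u_i^*$ replaces $s_i$ by $-u_i^*s_iu_i$, so we may assume that $\max\spec(s_i)=\|s_i\|$. Conjugation by $u_i$ commutes with $E_{I\setminus D}$ and fixes $A_{F'}$. As $s_i$ is a matrix over $N_{J_{i+1}}$, it follows that
\[
\|E_{J_{i+1}\setminus D}(s_i)-s_i\|=\|E_{I\setminus D}(s_i)-s_i\|\leq4\varepsilon.
\]
By (a), $s_i$ is within $2\varepsilon$ of a self-adjoint matrix $t$ over finitely many factors of $A$. Put $t_i=E_{J_{i+1}\setminus D}(t)$, and let $F_i\subset J_{i+1}\setminus D$ be a finite set supporting both $u_i$ and $t_i$. This gives (\ref{choice}).

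The automorphisms $g_i=\mathrm{Ad}(u_i)$ commute, and $g_j(t_i)=t_i$ for $j\neq i$. Let $g_\sigma$ be the product of those $g_i$ with $\sigma_i=1$. Then
\[
2^{-m}\sum_\sigma\big(g_\sigma(Y_\sigma)-Y_\sigma\big)=\frac12\sum_i\Big(\prod_{j\neq i}\frac{\id+g_j}{2}\Big)(s_i).
\]
By (\ref{deep}) and (\ref{choice}) we obtain $\|\sum_it_i\|\leq4\rho+6m\varepsilon$. The $t_i$ lie in distinct tensor factors, so $\max\spec(\sum_it_i)=\sum_i\max\spec(t_i)\geq\sum_i(o_i-7\varepsilon)$. Therefore
\begin{equation}\label{beta}
\beta:=\sum_i(o_i+\varepsilon)\leq4\rho+14m\varepsilon.
\end{equation}

Now put $z_i=E_{I\setminus J_i}(y_i)\in M_{n_i}\otimes N_{J_{i+1}\setminus J_i}$. For every finite $F\subset J_i$ we have
\[
y_i-z_i=\big(y_i-E_{I\setminus F}(y_i)\big)+E_{I\setminus F}\big(y_i-E_{I\setminus(J_i\setminus F)}(y_i)\big).
\]
Applying (a) to the first term and (\ref{average}) to the second gives $[y_i-z_i]\leq\varepsilon+o_i$. Hence $[\sum_i\sigma_iz_i]<\rho+\beta$ for every $\sigma$, and there is a finite set $F\subset I$ such that
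\[
\Big\|\sum_i\sigma_i\big(z_i-E_F(z_i)\big)\Big\|\leq2(\rho+\beta)\qquad\text{for every }\sigma.
\]
The summands are again self-adjoint and lie in distinct tensor factors, so for a suitable $\sigma$ their norms add. Thus $\sum_i[z_i]\leq2(\rho+\beta)$ and $\sum_i[y_i]\leq2\rho+3\beta$. The result follows from (\ref{beta}).
\end{proof}

We turn to the tools for the counterexamples, which will be close in the following strong sense.

\begin{definition}
Unital subalgebras $C,C'$ of a unital $C^*$-algebra $\mathcal E$ are \emph{locally $\gamma$-conjugate} if there are increasing nets of unital subalgebras $C_i\subset C$ and $C_i'\subset C'$ with dense unions, and unitaries $u_i\in\mathcal E$, such that $\|u_i-1\|\leq\gamma$ and $u_iC_iu_i^*=C_i'$.
\end{definition}

In this case $d(D\otimes C,D\otimes C')\leq2\gamma$ for every $C^*$-algebra $D$. In particular $d_{\cb}(C,C')\leq2\gamma$.

To obtain simple algebras we use a variant of the construction in \cite{Goo}. Fix a unital $C^*$-algebra $\mathcal E$, a UHF algebra $S$, and unital $^*$-homomorphisms $\pi_n:\mathcal E\longrightarrow S$ for $n\geq1$, such that $\{\pi_n:n>m\}$ separates the points of $\mathcal E$ for every $m$. Let $S_0\subset S$ be the algebraic tensor product of the matrix factors of $S$. For $m\geq0$ put
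\[
T_m=(M_2\otimes S)^{\otimes m},\qquad P_m=(e_{11}\otimes1)^{\otimes m}\in T_m,
\]
and embed $T_m\otimes\mathcal E$ into $T_{m+1}\otimes\mathcal E=T_m\otimes M_2\otimes S\otimes\mathcal E$ by
\begin{equation}\label{connect}
x\otimes f\longmapsto x\otimes e_{11}\otimes1\otimes f+x\otimes e_{22}\otimes\pi_{m+1}(f)\otimes1.
\end{equation}
If $C\subset\mathcal E$ is a unital subalgebra, this maps $T_m\otimes C$ into $T_{m+1}\otimes C$. We denote the inductive limit by $G(C)$, so that $C\subset G(C)\subset G(\mathcal E)$. The algebra $U=G(\mathbb C1)$ is UHF.

\begin{lemma}\label{simple}
Let $C,C'\subset\mathcal E$ be unital subalgebras.
\begin{enumerate}[(i)]
\item $G(C)$ is simple and has a unique tracial state. The algebra $U$ is weakly dense in the tracial GNS representation of $G(\mathcal E)$.
\item If $C$ is locally AF, so is $G(C)$. If $C$ has a dense unital locally finite $^*$-subalgebra $L$ with $\pi_n(L)\subset S_0$ for all $n$, then $G(C)$ is AF.
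\item If $C$ and $C'$ are locally $\gamma$-conjugate, so are $G(C)$ and $G(C')$.
\end{enumerate}
\end{lemma}

\begin{proof}
A non-zero closed ideal of $G(C)$ contains a non-zero $x\in T_m\otimes C$ for some $m$. Choose $n>m$ with $(\id\otimes\pi_n)(x)\neq0$. Multiplying the image of $x$ by $1\otimes P_{n-m-1}\otimes(e_{22}\otimes1)\in T_n$ gives a non-zero element of $U$. Since $U$ is simple, the ideal contains $1$.

Each $T_m\otimes C$ has a tracial state, because it maps unitally to $T_m\otimes S$. By compactness, so does $G(C)$. If $x\in T_m\otimes C$, the projection $Q=1\otimes P_k\in T_{m+k}$ commutes with $x$, has trace $2^{-k}$, and satisfies $(1-Q)x\in U$. So, in the trace norm of any tracial state, $x$ is the limit of a fixed bounded sequence in $U$. This proves the rest of (i).

For (ii), each $T_m\otimes C$ is locally AF if $C$ is. Given $L$, the algebraic tensor products $(M_2\odot S_0)^{\odot m}\odot L$ are locally finite, increase with $m$, and have dense union. For (iii), use the subalgebras $T_m\otimes C_i$ and $T_m\otimes C_i'$ and the unitaries $1\otimes u_i\in T_m\otimes\mathcal E$.
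\end{proof}

Our last preliminary is a classical construction of Luzin \cite{Luz}, whose short proof we include. As usual, $\omega_1$ is the first uncountable ordinal.

\begin{lemma}\label{luzin}
There are infinite sets $a_\xi\subset\mathbb N$, for $\xi<\omega_1$, with pairwise finite intersections, and partitions $a_\xi=a_\xi^0\sqcup a_\xi^1$, with the following property. For every uncountable $X\subset\omega_1$ and every $l\in\mathbb N$, there are distinct $\xi,\eta\in X$ and $k>l$ with $k\in a_\xi^0\cap a_\eta^1$.
\end{lemma}

\begin{proof}
For finite $\xi$, let $a_\xi=a_\xi^0$ be pairwise disjoint infinite sets. For infinite $\eta$, list its predecessors without repetition as $\xi_1,\xi_2,\dots$, and choose $k_1<k_1'<k_2<k_2'<\cdots$ with
\[
k_j,k_j'\in a_{\xi_j}^0\setminus(a_{\xi_1}\cup\cdots\cup a_{\xi_{j-1}}).
\]
Put $a_\eta^1=\{k_j:j\geq1\}$ and $a_\eta^0=\{k_j':j\geq1\}$. Then $a_\eta^0$ is infinite and $a_\eta\cap a_{\xi_j}$ has at most $2j$ elements. Given $X$ and $l$, take $\eta\in X$ with infinitely many predecessors in $X$. One of them is $\xi_j$ with $k_j>l$, and $k_j\in a^0_{\xi_j}\cap a^1_\eta$.
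\end{proof}

\section{The Main Results}

We begin with UHF algebras, where the proof has two steps. First we show that, outside a countable set of tensor factors, a perturbation of size $\gamma$ really has size of order $\gamma^2$. Then we replace those countably many factors by their perturbation and apply the same estimate again.

Let $A=\bigotimes_{i\in I}M_{k_i}$ with $I$ uncountable, let $N$ be its tracial closure, and let $B\subset N$ be a unital subalgebra which is $\gamma$-close to $A$. Put $B_J=B\cap N_J$. Applying $E_J$ shows that $B_J\subset_\gamma A_J$ for every $J$. We call $J$ \emph{good} if it is countable and also $A_J\subset_\gamma B_J$. For every countable $J$ there is a countable $J'\supset J$ with $A_J\subset_\gamma B_{J'}$, since $A_J$ is separable. Iterating and taking the union, we see that every countable set is contained in a good one.

\begin{lemma}\label{square}
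There is a universal constant $K$ such that, if $0<\gamma\leq1/20$ in the situation above, then $A_{I\setminus J}\subset_{K\gamma^2}B$ for some countable $J\subset I$.
\end{lemma}

\begin{proof}
All implied constants in this proof are universal. In particular they do not depend on the size of any matrix.

A \emph{phase} of a unitary $x\in M_n(A)$ will mean a self-adjoint $y\in M_n(N)$ with $\|y\|\leq5\gamma$ and $e^{\mathrm iy}x\in M_n(B)$. If $J$ is good and $x\in M_n(A_J)$, then $x$ has a phase in $M_n(N_J)$. Indeed, polar decomposition gives a unitary $b\in M_n(B_J)$ with $\|b-x\|\leq4\gamma$, and we take $y=-\mathrm i\log(bx^*)$. In particular every unitary matrix over $A$ has a phase.

We make two observations. First, if $y$ is a phase of $x$, then
\begin{equation}\label{phase dist}
\dist\big(x,M_n(B)\big)\leq[y]+O(\gamma^2).
\end{equation}
This is because $x=e^{\mathrm iy}x-\mathrm iyx+O(\gamma^2)$, while for $a\in M_n(A)$ of norm $O(\gamma)$ the element $ax$ is within $O(\gamma^2)$ of $M_n(B)$. Second, suppose that $y,y'\in M_n(N)$ have norm $O(\gamma)$ and that $(1+\mathrm iy)x$ and $(1+\mathrm iy')x$ are both within $O(\gamma^2)$ of $M_n(B)$. Then $(y-y')x$ is within $O(\gamma^2)$ of an element of $M_n(B)$ of norm $O(\gamma)$. As $B\subset_\gamma A$, it follows that $[y-y']=O(\gamma^2)$.

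Now let $J$ be good. Let $x\in M_n(A_J)$ be a unitary with a phase $y\in M_n(N_J)$, and let $x'\in M_{n'}(A_{I\setminus J})$ be a unitary with a phase $y'$. In $M_n\otimes M_{n'}\otimes N$ the unitary $x'$ commutes with $x$ and with $y$. Hence both
\[
(e^{\mathrm iy'}x')(e^{\mathrm iy}x)=e^{\mathrm iy'}e^{\mathrm iy}\,xx'
\qquad\text{and}\qquad
(e^{\mathrm iy}x)(e^{\mathrm iy'}x')=e^{\mathrm iy}e^{\mathrm ixy'x^*}xx'
\]
are matrices over $B$. By the second observation there is $\varepsilon=K_0\gamma^2$, with $K_0>0$ universal, such that
\begin{equation}\label{phases}
[xy'x^*-y']\leq\varepsilon\qquad\text{and}\qquad[y''-y-y']\leq\varepsilon
\end{equation}
for every phase $y''$ of $xx'$.

We claim that, for some good $J$, every phase $y$ of every unitary matrix over $A_{I\setminus J}$ satisfies $[y]\leq57\varepsilon$. Otherwise we can choose recursively good sets $J_1\subset J_2\subset\cdots$ and unitaries $x_i\in M_{n_i}(A_{J_{i+1}\setminus J_i})$ with phases $y_i\in M_{n_i}(N_{J_{i+1}})$ such that $[y_i]>57\varepsilon$. The first inequality in (\ref{phases}), with $n=1$, is hypothesis (a) of Lemma \ref{add}.

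To check (b), fix $m$. For non-empty $\Sigma\subset\{1,\dots,m\}$ with largest element $k$, choose a phase $y_\Sigma$ of $\prod_{i\in\Sigma}x_i$ lying in $\big(\bigotimes_{i\in\Sigma}M_{n_i}\big)\otimes N_{J_{k+1}}$, and put $y_\emptyset=0$. The second inequality in (\ref{phases}), with $J=J_k$, gives $[y_\Sigma-y_{\Sigma\setminus\{k\}}-y_k]\leq\varepsilon$. By induction,
\[
\Big[\sum_{i\in\Sigma}y_i\Big]\leq[y_\Sigma]+|\Sigma|\varepsilon\leq5\gamma+|\Sigma|\varepsilon.
\]
A signed sum is a difference of two such sums, so (b) holds with $\rho=11\gamma+m\varepsilon$. Lemma \ref{add} now yields
\[
57m\varepsilon\leq\sum_{i=1}^m[y_i]\leq154\gamma+56m\varepsilon,
\]
which is false for large $m$. This proves the claim. The lemma follows from (\ref{phase dist}), because the unit ball of $M_n(A_{I\setminus J})$ is the closed convex hull of its unitaries.
\end{proof}

We can now prove the first main result.

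\begin{theorem}\label{uhf}
There is a constant $\delta>0$ with the following property. If $A,B\subset B(H)$ are $C^*$-algebras, $A$ is a UHF algebra of arbitrary density and $d(A,B)<\delta$, then $A\cong B$.
\end{theorem}

\begin{proof}
By Theorem \ref{known}(iii) we may assume that $A=\bigotimes_{i\in I}M_{k_i}$ with $I$ uncountable. Fix $0<\gamma\leq1/80$ such that $16K\gamma<1$, and such that every $C^*$-algebra $\gamma$-close to a separable UHF algebra is isomorphic to it.

We first move $B$ into the tracial closure $N$ of $A$. In the universal representation of $C^*(A,B)$, the weak closure of $A$ is $A^{**}$. If $\delta$ is small enough, Theorem \ref{known} allows us to replace $B$ by a unitary conjugate with $B\subset A^{**}$ and $d_{\cb}(A,B)\leq\gamma$. The canonical map $A^{**}\longrightarrow N$ is isometric on $A$, and hence injective on $B$. We may therefore assume that $B\subset N$ is $\gamma$-close to $A$. It contains the unit of $N$, as it contains an element which is invertible in $N$.

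For countable $J$, let $\sigma(J)\leq\gamma$ be the least constant with $A_{I\setminus J}\subset_{\sigma(J)}B$. This decreases as $J$ grows. Its infimum $\sigma$ is therefore attained at some countable set $J$, which we may take to be good. Then $B_J\cong A_J$ by the choice of $\gamma$. By Kaplansky's density theorem, every contraction in $N_J$ is within $2\gamma$ of the weak closure of $B_J$. So this weak closure, being a closed subspace of $N_J$, is all of $N_J$. Thus
\[
\widetilde A=C^*(B_J,A_{I\setminus J})\cong B_J\otimes A_{I\setminus J}\cong A
\]
is a tensor product of matrix algebras indexed by $I$. It has the same factors as $A$ outside $J$, and its tracial closure is $N$.

Lemma \ref{near}(i) with $P=B_J$ gives $\widetilde A\subset_\sigma B$. With $P=A_{I\setminus J}$ it gives $A\subset_\gamma\widetilde A$, and so $B\subset_{3\gamma}\widetilde A$. By Lemma \ref{near}(ii), $\widetilde A$ and $B$ are $4\sigma$-close. If $\sigma>0$, Lemma \ref{square} applied to this pair gives a countable set $J'\supset J$ with
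\[
\sigma(J')\leq16K\sigma^2<\sigma,
\]
which contradicts the definition of $\sigma$. Hence $\sigma=0$ and $B=\widetilde A\cong A$.
\end{proof}

We now construct the simple AF-algebras. Let $e_t\in M_2$ be the projection onto the line spanned by $(\cos t,\sin t)$, and let $\mathcal E=\ell^\infty(\mathbb N,M_2)$. Fix sets as in Lemma \ref{luzin}. Given a function $\theta:\omega_1\longrightarrow[0,\pi/4]$, define projections $p_\xi\in\mathcal E$ by
\[
p_\xi(k)=\begin{cases}e_0&\text{if }k\in a_\xi^0,\\ e_{\theta(\xi)}&\text{if }k\in a_\xi^1,\\ 0&\text{if }k\notin a_\xi.\end{cases}
\]
Let $C_\theta$ be the $C^*$-algebra generated by $1$, $c_0(\mathbb N,M_2)$ and these projections. Take $S=M_2$, and let $(\pi_n)$ be a sequence of point evaluations in which each point of $\mathbb N$ occurs infinitely often. We put $A_\theta=G(C_\theta)$.

Let $J\subset\omega_1$ be finite, and let $l$ be so large that the sets $a_\xi\cap(l,\infty)$, $\xi\in J$, are pairwise disjoint. The span $C_\theta(J,l)$ of $1$, the sequences vanishing beyond $l$, and the $p_\xi$ with $\xi\in J$ is then a finite dimensional $C^*$-algebra. These algebras form a directed family with dense union in $C_\theta$. For a second function $\theta'$, let $u(k)$ be the rotation through $\theta'(\xi)-\theta(\xi)$ if $k\in a_\xi^1\cap(l,\infty)$ for some $\xi\in J$, and let $u(k)=1$ otherwise. Then $uC_\theta(J,l)u^*=C_{\theta'}(J,l)$ and $\|u-1\|\leq\|\theta-\theta'\|_\infty$.

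By Lemma \ref{simple}, each $A_\theta$ is a simple unital AF-algebra with a unique tracial state, and
\begin{equation}\label{lipschitz}
d_{\cb}(A_\theta,A_{\theta'})\leq2\|\theta-\theta'\|_\infty.
\end{equation}
Here $U$ is the CAR algebra. So the tracial representation of $G(\mathcal E)$ acts on a separable Hilbert space, and all the $A_\theta$ are weakly dense in the same copy of the hyperfinite II$_1$ factor $\mathcal R$. Their density is $\aleph_1$, since $\|p_\xi-p_\eta\|=1$ for $\xi\neq\eta$.

The next two lemmas will allow us to recover the angles from $A_\theta$. Fix a separable unital $C^*$-algebra $D$. Call an element of $D\otimes A_\theta$ \emph{elementary} if it lies in some $D\otimes T_m\otimes C_\theta(J,l)$. The elementary elements form a dense $^*$-subalgebra. Each of them is a sequence in $D\otimes T_m\otimes M_2$ of the form
\begin{equation}\label{normal form}
x(k)=z\otimes1+\sum_{\xi\in J}y_\xi\otimes p_\xi(k)\qquad(k>l),
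\end{equation}
with $z,y_\xi\in D\otimes T_m$, and for each $k>l$ at most one term of the sum is non-zero. We put $y_\xi=0$ for $\xi\notin J$, and call $z$ the \emph{constant term} of $x$ and $y_\xi$ its \emph{coefficient at $\xi$}.

The quotient $C_\theta/c_0(\mathbb N,M_2)$ is the unitisation of $c_0(\omega_1)$. Hence $z$ and $z+y_\xi$ are obtained by applying characters of $C_\theta$ to the last tensor factor of $x$. In particular they are multiplicative in $x$, and $\|y_\xi\|\leq2\|x\|$. The connecting map (\ref{connect}) replaces $y_\xi$ by $y_\xi\otimes e_{11}\otimes1$. Therefore $|x|_\xi=\|y_\xi\|$ does not depend on $m$, and extends to a seminorm on $D\otimes A_\theta$ with $|x|_\xi\leq2\|x\|$. For every $x\in D\otimes A_\theta$, the set
\[
\supp(x)=\{\xi<\omega_1:|x|_\xi>0\}
\]
is countable, because $x$ is a limit of elementary elements.

\begin{lemma}\label{support}
If $\Lambda\subset\omega_1$ is countable, then $\{x\in D\otimes A_\theta:\supp(x)\subset\Lambda\}$ is separable.
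\end{lemma}

\begin{proof}
Let $C\subset C_\theta$ be generated by $1$, $c_0(\mathbb N,M_2)$ and the $p_\xi$ with $\xi\in\Lambda$. Suppose that $\supp(x)\subset\Lambda$, and approximate $x$ within $\varepsilon$ by an elementary element. The coefficients of the latter outside $\Lambda$ have norm at most $2\varepsilon$. Deleting the corresponding terms from (\ref{normal form}), for $k>l$, changes it by at most $2\varepsilon$ and gives an element of $D\otimes G(C)$. So $x$ lies in the separable algebra $D\otimes G(C)$.
\end{proof}

\begin{lemma}\label{angle}
For $\alpha<\omega_1$, let $x_\alpha\in D\otimes A_\theta$ be a self-adjoint contraction and let $\xi(\alpha)\in\supp(x_\alpha)$, with the $\xi(\alpha)$ pairwise distinct. Then there are self-adjoint elements $z$ and $y\neq0$ of a unital $C^*$-algebra, and a number $t$ in the closure of $\{\theta(\xi(\alpha)):\alpha<\omega_1\}$, with the following properties.
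\begin{enumerate}[(i)]
\item If $q$ is a polynomial in two non-commuting variables and $q(x_\alpha,x_\beta)=0$ for all $\alpha\neq\beta$, then
\[
q(z\otimes1+y\otimes e_0,\ z\otimes1+y\otimes e_t)=0.
\]
\item If $\xi(\alpha)\notin\supp(x_\beta)\cup\supp(x_\alpha x_\beta)$ for all $\beta<\alpha$, then $yz=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Passing to an uncountable subfamily, we may assume that $|x_\alpha|_{\xi(\alpha)}\geq c$ for a fixed $c>0$. Fix $n\in\mathbb N$. Choose self-adjoint contractions
\[
\tilde x_\alpha\in D\otimes T_{m_\alpha}\otimes C_\theta(J_\alpha,l_\alpha)
\]
with $\|\tilde x_\alpha-x_\alpha\|\leq1/n$ and $\xi(\alpha)\in J_\alpha$. Let $z_\alpha$ be the constant term of $\tilde x_\alpha$, and let $y_\alpha$ be its coefficient at $\xi(\alpha)$. Each $D\otimes T_m$ is separable. So there is an uncountable set of indices on which $m_\alpha=m$ and $l_\alpha=l$ are constant, and on which both $z_\alpha$ and $y_\alpha$ vary by at most $1/n$. By Lemma \ref{luzin} it contains distinct $\alpha,\beta$ such that some $k>l$ lies in $a^0_{\xi(\alpha)}\cap a^1_{\xi(\beta)}$. By (\ref{normal form}),
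\[
\tilde x_\alpha(k)=z_\alpha\otimes1+y_\alpha\otimes e_0,\qquad
\tilde x_\beta(k)=z_\beta\otimes1+y_\beta\otimes e_{\theta(\xi(\beta))}.
\]

Put $D_n=D\otimes T_m$, $z^{(n)}=z_\alpha$, $y^{(n)}=y_\alpha$ and $t_n=\theta(\xi(\beta))$. After passing to a subsequence, $t_n$ converges to some $t$. Let $z$ and $y$ be the classes of the bounded sequences $(z^{(n)})$ and $(y^{(n)})$ in $\prod_nD_n/\bigoplus_nD_n$. Since $\|y^{(n)}\|\geq c-2/n$, we have $y\neq0$. Evaluation at $k$ is a $^*$-homomorphism on $D\otimes T_m\otimes C_\theta$, and $\|q(\tilde x_\alpha,\tilde x_\beta)\|=O(1/n)$ for each $q$ as in (i). This proves (i).

For (ii), let $\mu$ be the larger and $\nu$ the smaller of $\alpha$ and $\beta$. The coefficient $y'$ of $\tilde x_\nu$ at $\xi(\mu)$ has norm at most $2/n$. The coefficient of $\tilde x_\mu\tilde x_\nu$ at $\xi(\mu)$ has norm at most $4/n$, and it equals
\[
(z_\mu+y_\mu)(z_\nu+y')-z_\mu z_\nu=y_\mu z_\nu+(z_\mu+y_\mu)y'.
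\]
Hence $\|y_\mu z_\nu\|\leq6/n$, and so $yz=0$.
\end{proof}

The following is our second main result. The number $2^{\aleph_1}$ is the largest possible, since there are at most that many isomorphism classes of $C^*$-algebras of density $\aleph_1$.

\begin{theorem}\label{af}
There is a $C^*$-algebra $A\subset\mathcal R$, and for every $\gamma>0$ a family of $2^{\aleph_1}$ $C^*$-algebras $B_g\subset\mathcal R$ with $d_{\cb}(A,B_g)<\gamma$, such that the following hold for every separable $C^*$-algebra $D$.
\begin{enumerate}[(i)]
\item $A$ and all the $B_g$ are simple unital AF-algebras of density $\aleph_1$ with a unique tracial state, and they are weakly dense in $\mathcal R$.
\item $A$ has a non-separable commutative $C^*$-subalgebra, but $D\otimes B_g$ has none. In particular, $A$ does not embed into $D\otimes B_g$.
\item $B_g$ does not embed into $D\otimes B_{g'}$ when $g\neq g'$.
\end{enumerate}
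\end{theorem}

\begin{proof}
We may assume that $\gamma<1$ and that $D$ is unital. Let $A=A_\theta$ for $\theta=0$. Choose distinct numbers $s_{\alpha,i}\in(0,\gamma/4)$ for $\alpha<\omega_1$ and $i\in\{0,1\}$. For $g:\omega_1\longrightarrow\{0,1\}$, let $\theta_g$ be a function whose values are exactly the numbers $s_{\alpha,g(\alpha)}$, each taken uncountably often. Put $B_g=A_{\theta_g}$. We have already proved (i), and the distance estimate follows from (\ref{lipschitz}).

In $A$ the projections $p_\xi$ commute, and they generate a non-separable algebra. Suppose that $D\otimes B_g$ has a non-separable commutative $C^*$-subalgebra. By Lemma \ref{support}, it contains self-adjoint contractions $x_\alpha$, $\alpha<\omega_1$, with pairwise distinct indices $\xi(\alpha)\in\supp(x_\alpha)$. Passing to an uncountable subfamily, we may assume that the numbers $\theta_g(\xi(\alpha))$ are bounded away from zero. Lemma \ref{angle} gives self-adjoint elements $z$ and $y\neq0$, and $t\in(0,\pi/4]$, such that $z\otimes1+y\otimes e_0$ commutes with $z\otimes1+y\otimes e_t$. This says that
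\[
(zy-yz)\otimes(e_t-e_0)+y^2\otimes(e_0e_t-e_te_0)=0.
\]
Subtracting the $(2,1)$ entry from the $(1,2)$ entry leaves $2\sin t\cos t\,y^2=0$. This contradiction proves (ii).

Let $g\neq g'$, and suppose that $\Phi:B_g\longrightarrow D\otimes B_{g'}$ is an embedding. Choose a value $s$ of $\theta_g$ which is not a value of $\theta_{g'}$, and consider the uncountably many projections $p_\eta\in B_g$ with $\theta_g(\eta)=s$. If $p$ and $p'$ are two distinct such projections, then $pp'\in c_0(\mathbb N,M_2)$. Moreover, their coordinates all lie in $\{0,e_0,e_s\}$, so
\begin{equation}\label{identity}
w(w-1)(w-\cos^2s)=0,\qquad\text{where }w=pp'p.
\end{equation}
The supports of the elements of the separable algebra $\Phi(c_0(\mathbb N,M_2))$ are contained in one countable set $\Lambda$. The projections $\Phi(p_\eta)$ are at mutual distance one. By Lemma \ref{support} we can therefore choose among them, recursively for $\alpha<\omega_1$, distinct projections $x_\alpha$ together with indices
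\[
\xi(\alpha)\in\supp(x_\alpha)\setminus\Big(\Lambda\cup\bigcup_{\beta<\alpha}\supp(x_\beta)\Big).
\]
For $\beta<\alpha$ we have $\supp(x_\alpha x_\beta)\subset\Lambda$, so the hypothesis of Lemma \ref{angle}(ii) holds. Passing to an uncountable subfamily, we may assume that the numbers $\theta_{g'}(\xi(\alpha))$ are bounded away from both $0$ and $s$.

Lemma \ref{angle} now gives $t\in(0,\pi/4]\setminus\{s\}$ and self-adjoint elements $z$ and $y\neq0$ with $yz=0$, such that
\[
p=z\otimes1+y\otimes e_0\qquad\text{and}\qquad p'=z\otimes1+y\otimes e_t
\]
are projections satisfying (\ref{identity}). Then $z$ and $y$ are orthogonal projections, and $pp'p=z\otimes1+\cos^2t\,y\otimes e_0$ has $\cos^2t$ in its spectrum. Since $\cos^2t\notin\{0,1,\cos^2s\}$, this contradicts (\ref{identity}) and proves (iii).
\end{proof}

\begin{remark}
The commutative subalgebra of $A$ in (ii) is nearly contained in $B_g$ but does not embed into it. So separability cannot be removed from the near inclusion theorem of \cite{HKW}, even for a commutative domain and a simple AF target. Tensoring with $\mathcal O_2$ gives arbitrarily close simple nuclear purely infinite $C^*$-algebras which are not isomorphic.
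\end{remark}

The perturbations in Theorem \ref{af} are still AF. Our last result shows that this can fail at larger densities. The obstruction now lies in $K_1$ of a separable subalgebra.

\begin{theorem}\label{not af}
For every cardinal $\kappa\geq\aleph_2$ there are simple unital locally AF algebras $B_t$, $0\leq t\leq\pi/4$, acting on one Hilbert space, each of density $\kappa$ and with a unique tracial state, such that $d_{\cb}(B_s,B_t)\leq2|s-t|$, and such that $B_t$ is AF if and only if $t=0$.
\end{theorem}

\begin{proof}
Let $\Omega=\{0,1,2\}^\kappa$ and $X=\{0,1\}^{\mathbb N}$, and fix a continuous surjection $h:X\longrightarrow\mathbb T$. Put
\[
\mathcal E=C(\Omega\times X,M_2),\qquad S=\Big(\bigotimes_\kappa M_3\Big)\otimes\Big(\bigotimes_{\mathbb N}M_2\Big)\otimes M_2,
\]
and let every $\pi_n$ be the embedding which sends $C(\Omega\times X)$ onto the diagonal of the first two factors. For $\lambda\in\mathbb T$, the unitaries
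\[
R_t(\lambda)=\begin{pmatrix}\cos t&-\bar\lambda\sin t\\ \lambda\sin t&\cos t\end{pmatrix}
\]
form a one-parameter group with $\|R_t(\lambda)-1\|\leq|t|$. For fixed $t$ and $\xi<\kappa$, define $v_\xi\in\mathcal E$ by
\[
v_\xi(\omega,x)=\begin{cases}0&\text{if }\omega_\xi=0,\\ e_{12}&\text{if }\omega_\xi=1,\\ R_t(h(x))\,e_{12}\,R_t(h(x))^*&\text{if }\omega_\xi=2.\end{cases}
\]

For finite $J\subset\kappa$, let $\mathcal I_J\subset\mathcal E$ consist of the functions which depend only on $\omega|_J$ and $x$, and which vanish whenever $\omega|_J$ has at most one non-zero coordinate. This is a finite direct sum of copies of $C(X,M_2)$. Let $C_t(J)$ be generated by $1$, $\mathcal I_J$ and the $v_\xi$ with $\xi\in J$. If $1_\xi$ is the indicator function of the set where $\xi$ is the only non-zero coordinate of $\omega|_J$, then
\begin{equation}\label{blocks}
C_t(J)=\mathcal I_J\oplus\mathbb C1_{\{\omega|_J=0\}}\oplus\bigoplus_{\xi\in J}C^*(1_\xi v_\xi),\qquad C^*(1_\xi v_\xi)\cong M_2.
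\end{equation}
These algebras are AF and increase with $J$. For any $\Lambda\subset\kappa$, let $C_t(\Lambda)$ be the closure of their union over finite $J\subset\Lambda$. We put $B_t=G(C_t(\kappa))\subset G(\mathcal E)$, an algebra of density $\kappa$.

Let $u\in\mathcal E$ equal $R_{t-s}(h(x))$ where $\omega|_J$ has exactly one non-zero coordinate and that coordinate is $2$, and let $u=1$ elsewhere. By (\ref{blocks}), $uC_s(J)u^*=C_t(J)$. Moreover, the locally constant functions in $C_0(\kappa)$ form a dense locally finite $^*$-subalgebra, which $\pi_n$ maps into $S_0$. Lemma \ref{simple} now gives all the assertions, except that $B_t$ is not AF when $t>0$.

Fix $t>0$. For $\xi\neq\eta$, put
\[
r=(\sin t\cos t)^{-1}\,v_\xi v_\xi^*\,v_\eta v_\eta^*\,v_\xi^*,\qquad w_{\xi\eta}=r+1-r^*r.
\]
Writing $\lambda=h(x)$, a direct computation shows that $r$ equals $\bar\lambda v_\xi v_\xi^*$ where $(\omega_\xi,\omega_\eta)=(1,2)$, equals $-\bar\lambda v_\xi v_\xi^*$ where $(\omega_\xi,\omega_\eta)=(2,1)$, and vanishes elsewhere. So $w_{\xi\eta}$ is a unitary. It has the form $q(v_\xi,v_\eta)$ for a $^*$-polynomial $q$ depending only on $t$.

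Suppose that $B_t$ has a dense locally finite $^*$-subalgebra $L$. Choose $v_\xi'\in L$ so close to $v_\xi$, uniformly in $\xi$, that
\begin{equation}\label{approx unitary}
\|q(v_\xi',v_\eta')-w_{\xi\eta}\|<1\qquad\text{for all }\xi\neq\eta.
\end{equation}
Choose countable sets $\Lambda_\xi\ni\xi$ with $v_\xi'\in G(C_t(\Lambda_\xi))$. As $\kappa\geq\aleph_2$, there is $\eta<\kappa$ outside $\bigcup_{\xi<\omega_1}\Lambda_\xi$. Then take $\xi<\omega_1$ outside $\Lambda_\eta$, so that
\begin{equation}\label{free}
\eta\notin\Lambda_\xi\qquad\text{and}\qquad\xi\notin\Lambda_\eta.
\end{equation}
Let $C$ be generated by $C_t(\Lambda_\xi)$ and $C_t(\Lambda_\eta)$, and write $w=w_{\xi\eta}\in C$. By (\ref{approx unitary}), $w$ is homotopic through invertible elements of $G(C)$ to an element of the finite dimensional algebra $C^*(1,v_\xi',v_\eta')$. Its class in $K_1(G(C))$ is therefore zero, and so it is already zero in $K_1(T_m\otimes C)$ for some $m$. By (\ref{connect}), the image of $w$ in $T_m\otimes C$ is
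\[
P_m\otimes w+w'\otimes1,
\]
where $w'$ is a unitary in $(1-P_m)T_m(1-P_m)$.

Let $\omega\in\Omega$ have $\omega_\xi=1$, $\omega_\eta=2$ and all other coordinates zero. By (\ref{free}), $\mathcal I_J$ vanishes on $\{\omega\}\times X$ for every finite $J$ contained in $\Lambda_\xi$ or in $\Lambda_\eta$. On $\{\omega\}\times X$, the remaining generators of $C$ are continuous functions of $h(x)$. Restriction to this set thus defines a unital $^*$-homomorphism $C\longrightarrow C(\mathbb T,M_2)$, which sends $w$ to $\lambda\mapsto\mathrm{diag}(\bar\lambda,1)$. It follows that the loop
\[
\lambda\longmapsto P_m\otimes\mathrm{diag}(\bar\lambda,1)+w'\otimes1
\]
has trivial class in $K_1(C(\mathbb T)\otimes T_m\otimes M_2)$. But Bott periodicity sends this class, up to sign, to the class of $P_m\otimes e_{11}$ in $K_0(T_m\otimes M_2)$, which has non-zero trace. This contradiction shows that $B_t$ is not AF.
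\end{proof}

\begin{remark}
The cardinal $\aleph_2$ in Theorem \ref{not af} is optimal. Suppose that $A$ is locally AF and that $B$ is sufficiently close to $A$. Enlarging countable sets alternately in $A$ and in $B$ places any countable subset of $B$ in a separable subalgebra which is close to a separable AF subalgebra of $A$. By Theorem \ref{known}(iii), $B$ is locally AF, and it has the same density as $A$. For density at most $\aleph_1$, locally AF algebras are AF \cite[Theorem 1.5]{FK}. Thus, of the two notions of a non-separable AF-algebra, only the local one used in \cite{Cas} is stable under perturbation in general. We do not know whether Theorem \ref{uhf} extends to all inductive limits of full matrix algebras, or whether its isomorphism can always be implemented by a unitary on $H$.
\end{remark}

\end{document}
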